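\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sn}[1]{|#1|_{\mathcal S}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tL}{\widetilde L}
\newcommand{\tK}{\widetilde K}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Spectral asymptotics with optimal remainder exponent for sub-Laplacians on contact manifolds}
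\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the eigenvalue counting function of a sub-Laplacian on any closed contact manifold of dimension $2n+1$ satisfies $N(E)=cE^{n+1}+O(E^n\log E)$. The exponent $n$ is optimal, and the logarithm cannot be replaced by $o(\log\log E)$. No symmetry or dynamical hypothesis is made, and coefficients of class $C^{2,\mu}$ suffice. The result holds for systems, including the Kohn Laplacian in intermediate degrees. For distributions modelled on an arbitrary Carnot group of homogeneous dimension $Q$ we obtain the remainder $O(E^{(Q-1)/2})$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold of dimension $2n+1$, $n\ge1$, equipped with a contact distribution $D\subset TM$, a metric on $D$ and a smooth positive measure. The operator we are interested in is the sub-Laplacian $L$, defined by the quadratic form
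\begin{equation}\label{subl}
 q[u]=\int_M \big|\,du|_D\,\big|^2 .
\end{equation}
Its spectrum is discrete, and we study the counting function
\[
 N(E)=\Tr \one_{(-\infty,E]}(L)
\]
as $E\to\infty$. It has been known since the work of M\'etivier \cite{Met} and Menikoff and Sj\"ostrand \cite{MS} that $N(E)\sim cE^{n+1}$.

For elliptic operators of second order, H\"ormander's theorem \cite{Hor} gives a remainder smaller than the leading term by a factor $E^{-1/2}$, and this is best possible. By analogy one expects $O(E^{n+1/2})$ here. On spheres and Heisenberg nilmanifolds, however, the eigenvalues are explicit and the remainder is only $O(E^n\log E)$. This leaves a basic question.
\begin{enumerate}
\item What is the optimal exponent of the remainder on a general contact manifold?
\end{enumerate}
We show that it is $n$. Related literature is discussed in Section~\ref{sec:prev}, after the results.

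\subsection{Assumptions and main results I}

Let $G$ be a Carnot group of homogeneous dimension $Q\ge3$, with Haar measure $dx$. Let $X=(X_1,\dots,X_m)$ be a basis of left-invariant vector fields of its first layer.

\begin{definition}
A distribution $D\subset TM$ is \emph{modelled on $G$} if $M$ is covered by charts with values in $G$ in which $D$ is spanned by $X_1,\dots,X_m$.
\end{definition}

By Darboux's theorem, a contact distribution is modelled on the Heisenberg group, for which $m=2n$ and $Q=2n+2$.

\begin{assumption}\label{ass}
The manifold $M$ is closed and has a smooth positive measure, and $D$ is modelled on $G$. We are given a Hermitian vector bundle $\mathcal E$ of rank $r$ with a smooth connection $\nabla$, and smooth metrics on the bundles involved. The operator $L$ is defined by the closure of
\[
 q[u]=\int_M\big\langle a\,(\nabla u|_D,u),(\nabla u|_D,u)\big\rangle,
 \qquad u\in C^\infty(M,\mathcal E).
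\]
Here $a$ is a Hermitian endomorphism of $(D^*\otimes\mathcal E)\oplus\mathcal E$ of class $C^{2,\mu}$ for some $\mu\in(0,1)$, and its block on $D^*\otimes\mathcal E$ is positive definite.
\end{assumption}

In a chart, a unitary frame and multiplication by the square root of the density identify square integrable sections with functions in $L^2(dx;\C^r)$. The form becomes
\begin{equation}\label{local}
 q_a[u]=\int\big\langle a\,(Xu,u),(Xu,u)\big\rangle\,dx,\qquad
 a=\begin{pmatrix}a^0&a^1\\ a^{1*}&a^2\end{pmatrix},\quad a^0>0,
\end{equation}
where we keep the letter $a$ for the new matrix. Let $L_y$ be the left-invariant operator on $G$ with form $\int\langle a^0(y)Xu,Xu\rangle$. Put
\begin{equation}\label{const}
 e(y)=\frac{\operatorname{tr}\,e^{-L_y}(0,0)}{\Gamma(1+Q/2)},\qquad c=\int_M e(y)\,dy .
\end{equation}
The integral is computed with a partition of unity subordinate to the charts. It is the usual Weyl constant.

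\begin{thm}\label{main1}
Suppose Assumption~\ref{ass} holds, with $D$ a contact distribution and $\dim M=2n+1$. Then there is a constant $C$ such that
\[
 |N(E)-cE^{n+1}|\le CE^n\log E\qquad\text{for all }E\ge2 .
\]
\end{thm}

\begin{remark}
Equivalently, the $j$-th eigenvalue is $(j/c)^{1/(n+1)}+O(\log j)$. In this form it is clear that a bounded potential may be added to $L$. For the sub-Laplacian \eqref{subl}, let $\alpha$ be a local contact form and let $\pm i\omega_1,\dots,\pm i\omega_n$, $\omega_l>0$, be the eigenvalues of $d\alpha|_D$ with respect to the metric. Then
\[
 c=\frac{2}{(n+1)!\,(2\pi)^{n+1}}\int_M\sum_{\beta\in\N_0^n}
 \Big(\sum_l(2\beta_l+1)\omega_l\Big)^{-n-1}|\alpha\wedge(d\alpha)^n| .
\]
\end{remark}

The standard sphere shows that the exponent cannot be lowered.

\begin{prop}\label{sphere}
For the standard sub-Laplacian on $S^{2n+1}$,
\[
 \limsup_{E\to\infty}\frac{|N(E)-cE^{n+1}|}{E^n\log\log E}>0 .
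\]
\end{prop}

\begin{example}
Let $M$ be a compact strictly pseudoconvex CR manifold with a Levi metric, and let $1\le p\le n-1$. Up to terms of lower horizontal order, the form of the Kohn Laplacian on $(0,p)$-forms is
$\frac{n-p}{n}\norm{\nabla^{0,1}u}^2+\frac pn\norm{\nabla^{1,0}u}^2$; see \cite{FS}. Thus Theorem~\ref{main1} supplies the remainder $O(E^n\log E)$ in the Weyl law of Stanton and Tartakoff \cite{ST}.
\end{example}

\subsection{Assumptions and main results II}

Part of the argument works for every model group, and gives the analogue of H\"ormander's estimate.

\begin{thm}\label{main2}
Suppose Assumption~\ref{ass} holds. Then $N(E)=cE^{Q/2}+O(E^{(Q-1)/2})$.
\end{thm}

\begin{example}
Engel distributions are modelled on the Engel group, so their sub-Laplacians satisfy $N(E)=cE^{7/2}+O(E^3)$. By the theorems of Darboux and Engel, Theorem~\ref{main2} covers all equiregular sub-Riemannian structures in dimensions three and four.
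\end{example}

\begin{remark}
We do not determine the exact logarithmic factor in Theorem~\ref{main1}. For $S^3$ this is already a variant of the classical problem of the error term for the sum-of-divisors function \cite{Wal}. We also do not claim that the regularity $C^{2,\mu}$ or the exponent in Theorem~\ref{main2} is optimal. Distributions that are not modelled on a group are not treated.
\end{remark}

\subsection{Previous work}\label{sec:prev}

The leading term and the heat expansion are well understood; see \cite{Met,MS,ST,Pon,CHT1,CHT2}. A remainder estimate for operators with multiple characteristics is given in \cite{Moh}. Melrose \cite{Mel} analysed the wave equation for symplectic characteristics of codimension two, which includes contact three-manifolds. Savale \cite{Sav} obtained the remainder of Theorem~\ref{main2} for smooth quasi-contact structures in dimension four. Control of the wave group for bounded times cannot by itself give less than $E^{(Q-1)/2}$. For nilmanifolds, where the spectrum is explicit, see \cite{Str}. We are not aware of an earlier bound with the exponent of Theorem~\ref{main1} for general contact manifolds, even for smooth data in dimension three.

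Our method starts from the scheme of Mikkelsen \cite{Mik} for elliptic operators with non-smooth coefficients, which builds on work of Zielinski \cite{Zie} and Bronstein and Ivrii \cite{BI}. With $h=E^{-1/2}$, the form is framed between two forms whose coefficients are smoothed at scale $h^{1-\delta}$. For the framing operators, the trace of the propagator is computed for very short times. For longer times it is shown to be negligible by a complex deformation of a conjugation that moves the energy, as in Dimassi and Sj\"ostrand \cite{DS}.

In \cite{Mik} that conjugation is a translation in momentum. We use the dilations of $G$ instead, and we replace the pseudo-differential calculus by smoothing along the conjugating group. These tools come from complex scaling \cite{AC} and Mourre theory \cite{Mou,ABG}. The short time expansion is the familiar one by nilpotent approximation, as in \cite{CHT2}.

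The additional factor $E^{-1/2}$ in Theorem~\ref{main1} comes from the slow motion of states with large momentum transverse to $D$. Such a gain from slow drift is central to Ivrii's work on strong magnetic fields \cite{Ivr}, and the drift along the Reeb flow is studied in \cite{CHT1}. There it is obtained from normal forms. We obtain it from a single commutator with a compactly supported contact vector field (Lemma~\ref{compare}). For this reason, resonances and crossings among the $\omega_l$ cause no difficulty.

\section{Preliminaries and notation}

\subsection{Notation and definitions}

We write $\norm\cdot_p$ for Schatten norms and $\sn F$ for a Schwartz seminorm of $F$. The order of this seminorm may change from line to line, but it never depends on $h$ or $F$. For operators, $O(h^\infty)$ refers to the operator norm unless we say otherwise.

The dilations of $G$ are $\delta_\kappa$, $\kappa\in\R$; they multiply the $j$-th layer by $\kappa^j$. The Carnot--Carath\'eodory balls are $B(y,\rho)$. We write $L_a$ for the operator of the form \eqref{local} on $G$, and put $L_0=-\sum X_j^2$ and $H_0=h^2L_0$. Finally, $a^{(\kappa)}$ is the matrix with blocks $a^0,\kappa a^1,\kappa^2a^2$.

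We use three standard facts.
\begin{enumerate}
\item[(F1)] $\norm u_{L^2(B(y,\rho))}\le C\rho\norm{Xu}_{L^2(G)}$. This follows from the Sobolev inequality on $G$ \cite{Fol}.
\item[(F2)] The Dirichlet realisation of $L_0$ on a bounded open set $\Omega$ has at most $C|\Omega|E^{Q/2}$ eigenvalues below $E$. This follows by domination of its heat kernel. A partition of unity then gives $N(E)\le C(1+E)^{Q/2}$ on $M$.
\item[(F3)] If $L_a\ge0$, then $\cos(t\sqrt{L_a})$ enlarges supports by at most $C|t|$. The function $\cos(t\sqrt{L_a})u$ depends only on the form in a $C|t|$-neighbourhood of $\supp u$. The same holds on $M$ and for Dirichlet realisations; see \cite{Sik}.
\end{enumerate}
We also need the following version of the Fourier Tauberian theorem.

\begin{lemma}\label{taub}
Let $\mm,\widetilde\mm$ be finite positive measures on $[0,2]$, and suppose $\widetilde\mm$ has density at most $\beta$. If their Fourier transforms differ by at most $\eta$ on $[-\tau_0,\tau_0]$, where $\tau_0\ge1$, then
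\[
 |\mm([0,1])-\widetilde\mm([0,1])|\le C(\beta/\tau_0+\eta\tau_0).
\]
\end{lemma}

\begin{proof}
Take a Schwartz function $w\ge0$ of integral one, positive on $[-1,1]$, with $\supp\hat w\subset[-1,1]$. Let $w_0=\tau_0w(\tau_0\,\cdot)$. Then $|w_0*(\mm-\widetilde\mm)|\le C\eta\tau_0$. Hence both measures give mass at most $C(\beta/\tau_0+\eta)$ to every interval of length $1/\tau_0$. It follows that $\mm([0,1])=\int_{-1}^1w_0*\mm+O(\beta/\tau_0+\eta)$, and likewise for $\widetilde\mm$. Subtracting the two identities gives the claim.
\end{proof}

\subsection{Approximation of quadratic forms}

Adding a constant to $L$ does not affect the theorems. We therefore assume that the full matrix $a$ is positive definite. Set
\[
 \delta=\frac{\mu}{2+\mu},\qquad\varepsilon=h^{1-\delta},\qquad\text{so that}\qquad\varepsilon^{2+\mu}=h^2 .
\]

\begin{definition}
An $h$-dependent coefficient $a$ is \emph{rough} if it is uniformly positive definite, uniformly bounded in $C^{2,\mu}$, and satisfies $|\partial^\alpha a|\le C_\alpha\varepsilon^{1-|\alpha|}$ for $|\alpha|\ge1$.
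\end{definition}

\begin{prop}\label{frame}
For small $h$ there are rough coefficients $a^\pm$ with $a^-\le a\le a^+$ and $|a^\pm-a|\le Ch^2$.
\end{prop}

\begin{proof}
Use a partition of unity, and convolve in each chart at scale $\varepsilon$ with a real test function of integral one whose moments of orders one and two vanish. The result $a^\varepsilon$ is rough, and $|a^\varepsilon-a|\le C\varepsilon^{2+\mu}$ by Taylor's formula. Take $a^\pm=(1\pm C'h^2)a^\varepsilon$ with $C'$ large.
\end{proof}

From here until Section~\ref{sec:end}, $a$ denotes a rough coefficient, $L$ its operator on $M$, and $H=h^2L$.

\subsection{Model operators}

Let $y$ range over a compact subset of a chart, and let $h\le\rho\le\rho_0$. A left translation brings $y$ to the origin and preserves the bounds on $a$. Fix $\theta\in C_0^\infty(B(0,2);[0,1])$ equal to one on $B(0,1)$, and put $\theta_\rho=\theta\circ\delta_{1/\rho}$. The \emph{model with centre $y$ and radius $\rho$} is the operator $\tL=L_{\tilde a}$ on $G$, where
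\[
 \tilde a=\theta_\rho a+(1-\theta_\rho)\begin{pmatrix}a^0(y)&0\\0&0\end{pmatrix}.
\]
We write $\tH=h^2\tL$. The model agrees with $L$ on $B(y,\rho)$, and it satisfies $\tL\ge0$. The small constant $\rho_0$ is fixed in Lemma~\ref{dil}, independently of $h$.

\section{Functional calculus}

For an even Schwartz function $F$, write $F=\sum_{l\ge0}F_l$ using an even dyadic partition of unity on the Fourier side. Thus $\hat F_l$ is supported in $|t|\le2^{l+1}$, and $\sn{F_l}\le C_N2^{-lN}\sn F$ for every $N$. The seminorm on the right depends on $N$.

\begin{lemma}\label{calc}
Let $b$ range over the measurable Hermitian matrix functions on $G$ with $|b|\le C_0$ and $b^0\ge1/C_0$. Give this set the $L^\infty$ norm.
\begin{enumerate}
\item[(i)] For $f\in\mathcal S(\R)$, the map $b\mapsto(L_0+1)^{1/2}f(L_b)(L_0+1)^{1/2}$ is smooth in operator norm. Each of its derivatives is bounded by $C\sn f$.
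\item[(ii)] Let $B$ be a ball of radius $R\ge1$, and let $\Omega_l$ be the concentric ball of radius $R+C2^l$. For $L_b\ge0$, the operator $\one_BF_l(\sqrt{L_b})$ depends only on $b|_{\Omega_l}$. It is the restriction of a smooth trace class valued function of $b|_{\Omega_l}$, each derivative of which is bounded by $C|\Omega_l|\sn{F_l}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $C'$, the forms of $L_b+C'$ and $L_0+1$ are comparable. Hence
\[
 \norm{(L_0+1)^{1/2}(L_b-z)^{-1}(L_0+1)^{1/2}}\le C(1+|z|)/|\im z| .
\]
The derivatives of the resolvent are alternating products of resolvents and forms $q_{\dot b}$, and $|q_{\dot b}|\le\norm{\dot b}_\infty(L_0+1)$. The Helffer--Sj\"ostrand formula gives (i). The same proof applies to Dirichlet realisations, uniformly in the domain.

By (F3), in (ii) we may replace $L_b$ by its Dirichlet realisation $L'_b$ on $\Omega_l$. For $x\ge0$ write $F_l(\sqrt x)=f(x)(x+C')^{-Q}$, with $f\in\mathcal S(\R)$ and $\sn f\le C\sn{F_l}$. By (F2), $(L_b'+C')^{-1}$ and its derivatives in $b$ have $\norm\cdot_Q$-norm at most $C|\Omega_l|^{1/Q}$. Apply (i) to $f(L_b')$ and use H\"older's inequality.
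\end{proof}

We use this lemma after a dilation by $h$, which turns $\tH$ into $L_b$ with $b=\tilde a^{(h)}\circ\delta_h$. Let $\chi$ be bounded and supported in a ball of radius at most one. Summing over $l$ gives
\begin{equation}\label{trbound}
 \norm{\chi F(\sqrt{\tH})}_1\le Ch^{-Q}\sn F ,
\end{equation}
with corresponding bounds for derivatives with respect to the coefficients. Suppose next that $H_1,H_2$ are two of our operators, on $G$ or on $M$, which agree on the $\rho$-neighbourhood of $\supp\chi$. Then
\begin{equation}\label{locality}
 \big\lVert\chi\big(F(\sqrt{H_1})-F(\sqrt{H_2})\big)\big\rVert_1
 \le Ch^{-Q}\sum_{2^l\ge\rho/(Ch)}2^{lQ}\sn{F_l}.
\end{equation}
On $M$ the individual terms are bounded using (F2). For fixed $F$ and $\rho$, the right side is $O(h^\infty)$. Similarly, (F3) shows that $F(\sqrt{\tH})$ is $O(h^\infty)$ between sets at a fixed positive distance.

\begin{prop}\label{short}
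Let $\tH$ be a model of radius $\rho_0$, and let $\chi$ be a real test function supported where it agrees with $H$. There is $c_2=O(1)$ such that, for all even Schwartz functions $F$,
\[
 h^Q\Tr\chi^2F(\sqrt{\tH})
 =Q\int\chi^2e\,dy\int_0^\infty F(s)s^{Q-1}ds
 +c_2h^2\int_0^\infty F(s)s^{Q-3}ds+O(h^{2+\mu}\sn F).
\]
\end{prop}

\begin{proof}
Keep $\tilde a$ fixed and introduce an independent parameter $\kappa\in[-1,1]$. Let $L_{y,\kappa}\ge0$ have coefficient $x\mapsto\tilde a^{(\kappa)}(y\,\delta_\kappa x)$. Choose $\psi\in C_0^\infty(B(0,1/2))$ of integral one, and put
\[
 I(\kappa,F)=\int_G\Tr\big[\chi^2(y\,\delta_\kappa\cdot)\,\psi\,F(\sqrt{L_{y,\kappa}})\big]\,dy .
\]
Only $y$ in a fixed compact set contribute. For $\kappa\ne0$, the map $x\mapsto y\,\delta_\kappa x$ makes $L_{y,\kappa}$ unitarily equivalent to $\kappa^2\tL$. Moreover $\int\psi(\delta_{1/\kappa}(y^{-1}x))\,dy=|\kappa|^Q$. Therefore
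\begin{equation}\label{Ikappa}
 I(\kappa,F)=|\kappa|^Q\Tr\chi^2F(|\kappa|\sqrt{\tL}).
\end{equation}
In particular $I$ is even in $\kappa$.

As a function of $\kappa$ with values in $L^\infty(B(0,R))$, the coefficient of $L_{y,\kappa}$ has $C^{2,\mu}$ norm at most a fixed power of $1+R$. By Lemma~\ref{calc}(ii) and summation over $l$, the $C^{2,\mu}$ norm of $I(\cdot,F)$ is at most $C\sn F$. Hence
\[
 I(\kappa,F)=I_0(F)+\kappa^2I_2(F)+O(|\kappa|^{2+\mu}\sn F),
\]
where $I_0$ and $I_2$ are uniformly bounded tempered distributions.

By \eqref{Ikappa}, $I(\kappa,F(\lambda\,\cdot))=\lambda^{-Q}I(\lambda\kappa,F)$ for $\lambda>0$ and small $\kappa$. So $I_j$ is an even distribution, homogeneous of degree $Q-j-1\ge0$. It is therefore a multiple of $|s|^{Q-j-1}$. Since $L_{y,0}=L_y$, the choice $F(s)=e^{-s^2}$ identifies the multiple for $j=0$. Now take $\kappa=h$.
\end{proof}

\section{Smoothing along a group and properties of propagators}

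\subsection{Abstract estimates}

Let $U_s=e^{isA}$ be a unitary group, and write $T(s)=U_s^*TU_s$. A self-adjoint operator $K$ is called \emph{$\Gamma$-regular}, where $\Gamma\ge1$, if $K(s)-K$ is bounded and smooth in norm, and
\[
 \norm{K^{(j)}(0)}\le C_j\Gamma^{j-1}\qquad(j\ge1).
\]
Fix a real even function $\nu$ whose Fourier transform lies in $C_0^\infty((-1,1))$ and equals one near zero. For $\Lambda>0$ and $s\in\C$, define
\[
 T_\Lambda(s)=\int\Lambda\,\nu(\Lambda(s-s'))\,T(s')\,ds',\qquad T_\Lambda=T_\Lambda(0).
\]
For unbounded $K$, we apply this formula to $K(s)-K$ and add $K$ back. The family $T_\Lambda(s)$ is entire, and it equals $U_s^*T_\Lambda U_s$ for real $s$. In operator norm or in trace norm,
\begin{equation}\label{smooth}
 \sup_{|\im s|\le1/\Lambda}\norm{T_\Lambda^{(j)}(s)}\le C\norm{T^{(j)}(0)},
 \qquad\norm{T-T_\Lambda}\le C_j\Lambda^{-j}\norm{T^{(j)}(0)} .
\end{equation}
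If $T''(s)$ is uniformly $\mu$-H\"older continuous, then also $\norm{T-T_\Lambda}\le C\Lambda^{-2-\mu}$. The approximation bounds follow from Taylor's formula, since all moments of $\nu$ of positive order vanish.

\begin{lemma}\label{abstract}
Let $K$ be $\Gamma$-regular and let $k\ge\Gamma$.
\begin{enumerate}
\item[(i)] If $K$ is bounded and $\dist(I,I')\ge k$, then $\norm{\one_I(A)K\one_{I'}(A)}\le C_N(\Gamma/k)^N$ for all $N$.
\item[(ii)] There is $c_0>0$, depending only on $C_1$, such that for $|\tau|\le c_0k$ and all $N$,
\[
 \norm{\one_{\{0\}}(A)\,e^{i\tau K}\,\one_{[k,\infty)}(|A|)}\le C_N(\Gamma/k)^N .
\]
\item[(iii)] Suppose also that $K'(0)\ge1$ and $\norm{K''(0)}\le C$. There is $\Lambda_0$ such that, for $\Lambda\ge\Lambda_0$, all real $\tau$ and all trace class $T$,
\[
 |\Tr Te^{i\tau K}|\le C\big(e^{-|\tau|/(2\Lambda)}+|\tau|\norm{K-K_\Lambda}\big)\norm T_1+\norm{T-T_\Lambda}_1 .
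\]
\end{enumerate}
\end{lemma}

\begin{proof}
The support of $\hat\nu$ gives $\one_I(A)K_k\one_{I'}(A)=0$. So (i) follows from \eqref{smooth}.

For (ii), take $\Lambda=\sqrt{\Gamma k}$. Replacing $K$ by $K_\Lambda$ costs at most $|\tau|\norm{K-K_\Lambda}\le C_N(\Gamma/k)^N$. Let $u$ have compact $A$-spectral support in $[k,\infty)$, and let $Aw=0$. The identity
\[
 \langle e^{i\tau K_\Lambda}u,w\rangle=\langle e^{i\tau K_\Lambda(s)}e^{-isA}u,w\rangle
\]
extends from real to complex $s$. At $s=-i/\Lambda$ we have $\norm{K_\Lambda(s)-K_\Lambda}\le C/\Lambda$. The right side is therefore at most $e^{(C|\tau|-k)/\Lambda}\norm u\norm w$. This is sufficient when $C|\tau|\le k/2$. The negative spectrum of $A$ is treated with $s=i/\Lambda$.

For (iii), replacing $T,K$ by $T_\Lambda,K_\Lambda$ produces the last two terms. The entire function $s\mapsto\Tr T_\Lambda(s)e^{i\tau K_\Lambda(s)}$ is constant on the real line, hence constant. By \eqref{smooth},
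\[
 K_\Lambda(\pm i/\Lambda)=K_\Lambda\pm i\Lambda^{-1}K'(0)+O(\Lambda^{-2}).
\]
Thus $\pm\im K_\Lambda(\pm i/\Lambda)\ge1/(2\Lambda)$ for large $\Lambda$. Evaluate the trace at $s=\pm i/\Lambda$, with the sign of $\tau$.
\end{proof}

\subsection{Dilations of the model operators}

\begin{lemma}\label{dil}
Let $\rho_0$ be sufficiently small, and let $\tH$ be a model of radius $\rho\in[h,\rho_0]$ centred at the origin. Put
\[
 U_su=e^{Qs/2}u\circ\delta_{e^s},\qquad\Gamma=\max(1,\rho/\varepsilon).
\]
Then $K=\log\tH$ is $\Gamma$-regular and $K'(0)\ge1$. The function $K''(s)$ is bounded and $\mu$-H\"older continuous, uniformly in $h$ and $\rho$. Moreover, if $\norm{T^{(j)}(0)}_1\le C_j\Gamma^j\beta$ for all $j\ge0$, then for all $N$,
\begin{equation}\label{decay}
 |\Tr Te^{i\tau K}|\le C_N\beta\,(\Gamma/|\tau|)^N .
\end{equation}
If instead $\norm{T^{(j)}(0)}_1\le C\beta$ for $j\le2$, then
\begin{equation}\label{integrable}
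 |\Tr Te^{i\tau K}|\le C\beta\,(1+|\tau|)^{-1-\mu/4}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\tL(s)$ has coefficient $e^{2s}\tilde a^{(e^{-s})}\circ\delta_{e^{-s}}$. For $x\in B(0,C\rho)$ and $|s|\le1$, all derivatives of the curve $s\mapsto\delta_{e^{-s}}x$ are $O(\rho)$. So the $j$-th derivative in $s$ of the coefficient is $O(\Gamma^{j-1})$, and the coefficient is uniformly $C^{2,\mu}$ in $s$.

The first derivative of the leading block at $s=0$ is $2\tilde a^0+O(\rho)$. The other blocks are supported in $B(0,C\rho)$. By (F1), their forms are $O(\rho)\norm{Xu}^2$. Hence, for small $\rho_0$, the form of $\tL$ is comparable to $\norm{Xu}^2$, and $\tL'(0)\ge\tL$ as forms. In particular $\tH$ has trivial kernel.

We can now write $\tH(s)=\tH^{1/2}S(s)\tH^{1/2}$ as forms, with $S(s)$ bounded. Here $S(0)=1$, $S'(0)\ge1$, $\norm{S^{(j)}(0)}\le C_j\Gamma^{j-1}$, and $S$ is uniformly $C^{2,\mu}$ near zero. Let $R_t=(\tH+t)^{-1}$. When $\norm{S-1}<1$, the integral formula for the logarithm and the Neumann series give
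\[
 \log(\tH^{1/2}S\tH^{1/2})-\log\tH
 =\sum_{l\ge0}\int_0^\infty R_t\tH^{1/2}(S-1)\big[-\tH R_t(S-1)\big]^l\tH^{1/2}R_t\,dt .
\]
The integrals converge weakly. Since $\int_0^\infty\tH R_t^2\,dt=1$, the $l$-th term has norm at most $\norm{S-1}^{l+1}$. The left side is thus an analytic function of $S$ with universal bounds, and its derivative at $S=1$ is positive and unital. This proves the assertions about $K$ for small $s$. They extend to all $s$ by the group property.

Both trace estimates are trivial when $|\tau|$ is bounded, and \eqref{decay} is trivial when $|\tau|\le\Gamma$. Otherwise apply Lemma~\ref{abstract}(iii). For \eqref{decay}, take $\Lambda=\sqrt{\Gamma|\tau|}$. For \eqref{integrable}, take $\Lambda=|\tau|^{1-\mu/4}$, and use $\norm{K-K_\Lambda}\le C\Lambda^{-2-\mu}$ and $\norm{T-T_\Lambda}_1\le C\beta\Lambda^{-2}$.
\end{proof}

\section{Weyl law for the model operators}

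In this section and the next, $\tH$ is a model of radius $\rho_0$ centred at the origin, and $\chi\in C_0^\infty(B(0,\rho_0/4))$ is real. We fix a real $g\in C_0^\infty((1/2,2))$ equal to one near $1$.

\subsection{The local counting function}

\begin{prop}\label{modelweyl}
We have $\Tr\chi^2\one_{[0,1]}(\tH)=h^{-Q}\int\chi^2e\,dy+O(h^{2-Q})$.
\end{prop}

\begin{proof}
Put $\omega(\tau)=\Tr\chi^2g(\tH)^2\tH^{i\tau}$. We first show that, for every fixed $\delta'>0$,
\begin{equation}\label{omega}
 \omega(\tau)=O(|\tau|^{-\infty})\qquad\text{for }|\tau|\ge h^{-\delta'} .
\end{equation}

Suppose $|\tau|\ge h^{-1+\delta/2}$. By Lemma~\ref{calc}(ii), the operator $T=\chi^2g(\tH)^2$ satisfies the hypothesis of \eqref{decay} with $\beta=h^{-Q}$. Here $\Gamma\le h^{-1+\delta}$, so \eqref{omega} follows.

Suppose next that $h^{-\delta'}\le|\tau|\le h^{-1+\delta/2}$. Put $\rho=|\tau|h^{1-\delta/4}$, so that $h\le\rho\le h^{\delta/4}$. With $\psi$ as in Proposition~\ref{short}, write
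\[
 \chi^2=\rho^{-Q}\int\chi_y\,dy,\qquad
 \chi_y(x)=\chi^2(x)\,\psi(\delta_{1/\rho}(y^{-1}x)).
\]
The function $F(s)=g(s^2)^2|s|^{2i\tau}$ satisfies $\sn{F_l}\le C_N|\tau|^{C}(|\tau|2^{-l})^N$, and $\rho/h=|\tau|h^{-\delta/4}$. By \eqref{locality}, in $\Tr\chi_yF(\sqrt{\tH})$ we may replace $\tH$ by the model with centre $y$ and radius $\rho$. The error is $O(h^\infty)$.

For this smaller model, $\Gamma=\max(1,|\tau|h^{3\delta/4})$, so $\Gamma/|\tau|$ is bounded by a positive power of $h$. The derivatives of $\chi_y$ under dilations about $y$ are bounded. Hence \eqref{decay} applies again and gives $O(h^\infty)$. This proves \eqref{omega}.

Now let $\Theta$ be the convolution of $\one_{(-\infty,0]}$ with $\Lambda\nu(\Lambda\,\cdot)$, where $\Lambda=h^{-2\delta'}$. The Fourier transform of $\Theta-\one_{(-\infty,0]}$ is bounded, and it vanishes for $|\tau|\le h^{-\delta'}$ when $h$ is small. By \eqref{omega} and Fourier inversion,
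\[
 \Tr\chi^2\one_{[0,1]}(\tH)=\Tr\chi^2F(\sqrt{\tH})+O(h^\infty),
\]
where now
\[
 F(s)=(1-g(s^2)^2)\one_{[0,1]}(s^2)+g(s^2)^2\,\Theta(\log s^2).
\]
This $F$ is smooth and compactly supported, and $\sn F\le Ch^{-C\delta'}$ with an exponent constant independent of $\delta'$. Since the moments of $\nu$ vanish, $\int_0^\infty F(s)s^{Q-j-1}ds=(Q-j)^{-1}+O(h^\infty)$ for $j=0,2$. Choose $\delta'$ so that $C\delta'\le\mu$, and apply Proposition~\ref{short}.
\end{proof}

\subsection{Localisation in the vertical frequency}

On the Heisenberg group we use coordinates $(x,z)\in\R^{2n}\times\R$ in which $[X_l,X_{n+l}]=\partial_z$ and all other brackets of the $X_l$ vanish. Put $D_z=-i\partial_z$.

Let $k_j=2^j/h$ for $0\le j\le J$, where $J$ is the first index with $k_J\ge h^{-2}$. Choose a standard real dyadic partition $\sum_{j=0}^J\varphi_j(\zeta)^2=1$. The function $\varphi_j$ is supported in $|\zeta|\le2k_j$ if $j<J$, and in $|\zeta|\ge k_j/2$ if $j>0$. Put
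\[
 P_j=\chi\,\varphi_j(D_z),\qquad\text{so that}\qquad\sum_jP_jP_j^*=\chi^2 .
\]
We treat two cases together, attaching two numbers $k$ and $\beta$ to an operator $P$:
\begin{equation}\label{cases}
\begin{array}{llll}
 \text{any group }G: & P=\chi, & k=h^{-1}, & \beta=h^{-Q};\\[2pt]
 \text{Heisenberg group}:\ & P=P_j,\ & k=k_j,\ & \beta=k_jh^{-2n}.
\end{array}
\end{equation}
Define positive measures on $[0,2]$ by
\[
 \mm_P(I)=\norm{\one_I(\sqrt H)g(H)P}_2^2,\qquad
 \widetilde\mm_P(I)=\norm{\one_I(\sqrt{\tH})g(\tH)P}_2^2 .
\]

\begin{lemma}\label{density}
In both cases of \eqref{cases}, $\widetilde\mm_P$ has density at most $C\beta$.
\end{lemma}

\begin{proof}
Let $U_s$ be the dilation group, and put $Y=g(\tH)P$ and $T=YY^*$. It is enough to prove
\begin{equation}\label{Tbound}
 \norm{T^{(i)}(0)}_1\le C\beta\qquad(i\le2).
\end{equation}
Indeed, \eqref{integrable} then bounds the density in the variable $\log\tH$, and the change of variable is harmless on $\supp g$.

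Note that $P_j(s)=(\chi\circ\delta_{e^{-s}})\,\varphi_j(e^{2s}D_z)$ has bounded derivatives in $s$. Also, the coefficient of $\tH(s)$ has two uniformly bounded derivatives. If $P=\chi$ or $P=P_J$, then $\beta\ge h^{-Q}$, and \eqref{Tbound} follows from Lemma~\ref{calc}(ii).

Suppose $j<J$. Choose test functions $\chi_1,\dots,\chi_Q$ such that $\chi_1=1$ near $\supp\chi$ and $\chi_{l+1}=1$ near $\supp\chi_l$. Take $\phi\in C_0^\infty((-2,2))$ equal to one on $[-1,1]$, and set
\[
 \Pi_l=\phi(4^{-l}k^{-1}D_z)\,\chi_l .
\]
The joint spectral resolution of $L_0$ and $D_z$ gives, for $p=2$,
\[
 \norm{f(L_0,D_z)\chi_l}_p^p\le C\norm{\chi_l}_{L^p}^p
 \sum_{\alpha\in\N_0^n}\int|f((2|\alpha|+n)|\zeta|,\zeta)|^p\,|\zeta|^nd\zeta .
\]
Interpolation with the trivial operator norm bound extends this to all $p\ge2$. For $t>0$ we have $\sum_\alpha(1+t(2|\alpha|+n))^{-n-1}\le Ct^{-n}$. Taking $p=Q=2n+2$, we obtain
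\begin{equation}\label{schatten}
 \norm{(H_0+1)^{-1/2}\Pi_l}_Q^Q\le Ckh^{-2n}=C\beta .
\end{equation}

Take a real $g_1\in C_0^\infty((0,\infty))$ equal to one on $\supp g$. By Lemma~\ref{calc}(i), $g_1(\tH(s))$ is $\varepsilon^{-1}$-regular with respect to translations in $z$. Since $\varepsilon^{-1}/k\le h^\delta$, Lemma~\ref{abstract}(i) shows that it is $O(h^\infty)$ between spectral subspaces of $D_z$ at distance at least $k$. All the operators involved are also $O(h^\infty)$ between disjoint spatial cutoffs. Hence, for $s$ in a small fixed interval,
\[
 (1-\Pi_1)P(s)=O(h^\infty),\qquad(1-\Pi_{l+1})\,g_1(\tH(s))\,\Pi_l=O(h^\infty).
\]
As $g=gg_1^{Q-1}$, we conclude that $Y(s)=Y_0(s)+O(h^\infty)$, where
\[
 Y_0(s)=g(\tH(s))\Pi_Q\;g_1(\tH(s))\Pi_{Q-1}\cdots g_1(\tH(s))\Pi_1\;P(s).
\]
By Lemma~\ref{calc}(i) and \eqref{schatten}, each of the $Q$ factors containing a $\Pi_l$ is $O(1)$ in operator norm and $O(\beta^{1/Q})$ in $\norm\cdot_Q$. The same holds for its first two derivatives. H\"older's inequality gives $\norm{Y_0^{(i)}}_2\le C\beta^{1/2}$ for $i\le2$.

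Finally, $Y$, $Y_0$ and their first three derivatives have trace norms bounded by a power of $h^{-1}$. From $\norm\cdot_2^2\le\norm\cdot\,\norm\cdot_1$ we get $\norm{Y-Y_0}_2=O(h^\infty)$. Interpolation between derivatives in $s$ gives the same bound for the first two derivatives of $Y-Y_0$. Thus $\norm{Y^{(i)}(0)}_2\le C\beta^{1/2}$ for $i\le2$, and \eqref{Tbound} follows.
\end{proof}

\section{Proof of main theorems}

\subsection{Comparison with the model}

The next lemma says that a state of vertical frequency $k$ stays in the chart for semiclassical times of order $k$. Finite speed of propagation would only give times of order $h^{-1}$.

\begin{lemma}\label{compare}
There is $c_1>0$ such that, in both cases of \eqref{cases}, the Fourier transforms of $\mm_P$ and $\widetilde\mm_P$ differ by $O(h^\infty)$ for $|\tau|\le c_1k$. The estimate is uniform in $j$.
\end{lemma}

\begin{proof}
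Choose a real $f\in C_0^\infty((0,\infty))$ with $f(x)=\sqrt x$ on $\supp g$. Put $K=f(H)$ and $\tK=f(\tH)$. Choose a real $v\in C_0^\infty(B(0,\rho_0/2))$ equal to one near $\supp\chi$. We construct a self-adjoint operator $A$ on $L^2(G;\C^r)$ with three properties:
\begin{enumerate}
\item[(a)] $A$ annihilates every function that vanishes on $\supp v$;
\item[(b)] $\one_{[0,k/4)}(|A|)P=O(h^\infty)$;
\item[(c)] $\tK$ is $\varepsilon^{-1}$-regular with respect to $e^{isA}$.
\end{enumerate}

If $P=\chi$ or $P=P_0$, take $A=v/h$. Then (a) and (b) are clear. Conjugation replaces $hX$ by $hX+is(Xv)$, so (c) follows from Lemma~\ref{calc}(i).

If $P=P_j$ with $j\ge1$, consider the vector field
\[
 V=v\,\partial_z+\sum_{l=1}^n\big((X_{n+l}v)X_l-(X_lv)X_{n+l}\big).
\]
The commutation relations show that every $[V,X_l]$ is horizontal. So the flow $\Phi_s$ of $V$ preserves the contact distribution. Define
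\[
 e^{isA}u=|\det d\Phi_s|^{1/2}\,u\circ\Phi_s .
\]
Property (a) holds because $V$ is supported in $\supp v$.

Near $\supp\chi$ we have $V=\partial_z$, so $e^{isA}\chi=e^{isD_z}\chi$ for small $s$. Take $\phi\in C_0^\infty((-1/3,1/3))$ equal to one on $[-1/4,1/4]$. Fourier inversion gives $\phi(A/k)\chi=\phi(D_z/k)\chi+O(k^{-\infty})$. Also $\phi(D_z/k)\chi\varphi_j(D_z)=O(k^{-\infty})$, because the frequency supports are at distance at least $k/6$. This proves (b).

Since $\Phi_s$ preserves the distribution,
\[
 (hXe^{isA}u,\;e^{isA}u)=e^{isA}\big[W_s\,(hXu,u)\big]
\]
for a matrix function $W_s$ whose derivatives are all bounded, uniformly in $h$ and $|s|\le1$. The form of $\tH(s)$ in the variables $(hXu,u)$ therefore has coefficient $W_s^*(\tilde a^{(h)}\circ\Phi_{-s})W_s$. Its $i$-th derivative in $s$ is $O(\varepsilon^{1-i})$. Lemma~\ref{calc}(i) and the chain rule give (c).

Since $\varepsilon^{-1}/k\le h^\delta$, properties (a)--(c) and Lemma~\ref{abstract}(ii) imply
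\begin{equation}\label{stay}
 (1-\one_{\supp v})\,e^{i\tau\tK}P=O(h^\infty)\qquad(|\tau|\le c_1k).
\end{equation}
Embed the $L^2$ spaces over $M$ and $G$ in one Hilbert space by identifying their parts over $B(0,\rho_0)$. Extend $K$ and $\tK$ by zero. By \eqref{locality}, $(K-\tK)\one_{\supp v}=O(h^\infty)$. Together with \eqref{stay} and Duhamel's formula, this gives
\[
 (e^{i\tau K}-e^{i\tau\tK})P=O(h^\infty)\qquad(|\tau|\le c_1k).
\]
The two Fourier transforms are $\Tr P^*g(H)^2e^{i\tau K}P$ and $\Tr P^*g(\tH)^2e^{i\tau\tK}P$. By \eqref{trbound} and \eqref{locality},
\[
 \norm{P^*g(\tH)^2}_1\le Ch^{-Q},\qquad\norm{P^*(g(H)^2-g(\tH)^2)}_1=O(h^\infty).
\]
The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main1} and Theorem~\ref{main2}}\label{sec:end}

\begin{proof}
We first count eigenvalues for a rough coefficient. Lemmas~\ref{taub}, \ref{density} and \ref{compare} give
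\begin{equation}\label{block}
 |\mm_P([0,1])-\widetilde\mm_P([0,1])|\le C\beta/k .
\end{equation}
The right side is $Ch^{1-Q}$ for $P=\chi$. It is $Ch^{-2n}$ for each of the $O(\log h^{-1})$ operators $P_j$. Since $\sum_jP_jP_j^*=\chi^2$,
\[
 \Tr\chi^2\one_{[0,1]}(H)=\Tr\chi^2\big((1-g^2)\one_{[0,1]}\big)(H)+\sum_j\mm_{P_j}([0,1]).
\]
The same identity holds for $\tH$. It also holds with the single term $\mm_\chi([0,1])$ in place of the sum.

The function $(1-g^2)\one_{[0,1]}$ is smooth on $[0,\infty)$. By \eqref{locality}, its contributions for $H$ and $\tH$ agree up to $O(h^\infty)$. Using \eqref{block} and Proposition~\ref{modelweyl}, we obtain
\[
 \Tr\chi^2\one_{[0,1]}(H)=h^{-Q}\int\chi^2e\,dy+O(\mathcal R(h)).
\]
Here $\mathcal R(h)=h^{-2n}\log h^{-1}$ in the contact case, and $\mathcal R(h)=h^{1-Q}$ in general. Sum over a finite partition $\sum\chi^2=1$, where each $\chi$ is supported in a ball of radius $\rho_0/4$ in some chart. Writing $N_a$ and $c(a)$ to show the dependence on the coefficient, we get
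\begin{equation}\label{roughweyl}
 N_a(h^{-2})=c(a)h^{-Q}+O(\mathcal R(h))
\end{equation}
for every rough coefficient $a$.

Now let $a$ be the coefficient in Assumption~\ref{ass}, and take $h=E^{-1/2}$. Proposition~\ref{frame} and the min-max principle give
\[
 N_{a^+}(E)\le N(E)\le N_{a^-}(E).
\]
By Lemma~\ref{calc}(ii), $e(y)$ is a locally Lipschitz function of the matrix $a^0(y)$. Hence $c(a^\pm)=c+O(h^2)$. Since $h^{2-Q}=O(\mathcal R(h))$, both theorems follow by applying \eqref{roughweyl} to $a^\pm$.
\end{proof}

\subsection{Proof of Proposition~\ref{sphere}}

\begin{proof}
On spherical harmonics of bidegree $(p,p')$ in $\C^{n+1}$, the sub-Laplacian acts by $(2p+n)(2p'+n)-n^2$; see \cite{Fol2}. This space has dimension
\[
 \frac{p+p'+n}{n}\binom{p+n-1}{p}\binom{p'+n-1}{p'} .
\]
So the multiplicity of the eigenvalue $\ell-n^2$ is at least $C^{-1}\ell^n\sum1/d$. The sum runs over the factorisations $\ell=dd'$ with $d,d'\ge n$ and $d\equiv d'\equiv n\pmod2$.

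Let $\ell_0$ be the product of the odd primes up to $x$. Take $\ell=\ell_0$ if $n$ is odd, and $\ell=4\ell_0$ if $n$ is even. The theorems of Mertens and Chebyshev give, for large $x$,
\[
 \sum\frac1d\ge\frac12\prod_{\substack{2<p\le x\\ p\text{ prime}}}\Big(1+\frac1p\Big)-C\ge C^{-1}\log x\ge C^{-1}\log\log\ell .
\]
Thus $N$ has jumps of size at least $C^{-1}E^n\log\log E$ at arbitrarily large $E$. Since $cE^{n+1}$ is continuous, the remainder is at least half the jump on one side of each such point.
\end{proof}

\end{document}
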